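# The polynomial-time minimax risk of submatrix detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the smallest error probability with which a polynomial-time test can detect a $k\times k$ submatrix of mean at least $\lambda$ in a $p\times p$ Gaussian matrix. Under the planted clique hypothesis, Ma and Wu showed that the error is asymptotically at least $2/3$ when $\lambda\ll p/k^{2+\delta}$ and $\lambda\sqrt{\log p}$ is small. Under the same hypothesis, we show that the optimal error is $2\overline\Phi(\tau/2+o(1+\tau))$, with $\tau=\lambda k^2/p$, when the first condition is relaxed to $\lambda\le p^{1/2-\delta}/k$. For $k\ge p^{1/2+\varepsilon}$, this removes the factor $k^\delta$ from the detection boundary and gives the exact risk on the boundary. It also reveals a second transition near $\lambda=\sqrt p/k$, across which the best efficient error exponent changes from $\lambda^2k^4/(8p^2)$ to $\lambda^2k^2/8$. The same reduction identifies the computational threshold for support recovery. Under the partite planted clique hypothesis, it proves the planted dense subgraph recovery conjecture at constant edge density.

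## 1. Introduction

A computational lower bound for a testing problem is usually proved by mapping two indistinguishable distributions to the null and the alternative. Such an argument applies only where efficient tests are useless. Once an efficient test has some power, no such map exists, and the argument cannot say whether another efficient test does better.

This paper answers that question for submatrix detection. We show that summing all entries is asymptotically optimal among polynomial-time tests, until the signal is nearly strong enough to move the largest singular value.

### 1.1. Problem formulation

We work in the setting of Ma and Wu [18]. Let $\mathbb P_\theta$ be the law of $X=\theta+Z$, where $Z\in\mathbb R^{p\times p}$ has independent $N(0,1)$ entries. Let $\mathcal M(p,k,\lambda)$ consist of the matrices that are at least $\lambda>0$ on some rectangle $U\times V$ with $|U|,|V|\ge k$, and zero elsewhere. The risk of a test $\phi$ is
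$$
\mathcal E(\phi)=\mathbb P_0\{\phi=1\}+\sup_{\theta\in\mathcal M(p,k,\lambda)}\mathbb P_\theta\{\phi=0\},
$$
and $\mathcal E^*$ is its infimum over all tests. Throughout,
$$
p\to\infty,\qquad k\to\infty,\qquad k/p\to0. \tag{1}
$$
The signal-to-noise ratios of the total sum and of a single row sum are
$$
\tau=\frac{\lambda k^2}{p},\qquad \nu=\frac{\lambda k}{\sqrt p}.
$$

The main theorem of [18] assumes the planted clique hypothesis. It states that polynomial-time tests have $\liminf\mathcal E(\phi_p)\ge2/3$ if, for some $\delta>0$,
$$
\tau k^{\delta}\to0\quad\text{and}\quad\limsup\lambda\sqrt{\log p}\le1/6, \tag{2}
$$
and that linear-time tests have vanishing risk if $\tau\to\infty$ or $\liminf\lambda/\sqrt{\log p}>2$.

### 1.2. The penalty on the error probability

Take $k\asymp p^\alpha$ and $\lambda\asymp p^{-\beta}$, with $0<\alpha<1$ and $\beta>0$. Theorem 1 in Section 4 gives the following picture.

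| Region | Optimal polynomial-time risk |
|---|---|
| $\beta>2\alpha-1$ | $1-o(1)$ |
| $\beta=2\alpha-1$ | $2\overline\Phi(\tau/2)+o(1)$ |
| $\alpha-\frac12<\beta<2\alpha-1$ | $\exp\{-(1+o(1))\lambda^2k^4/(8p^2)\}$ |
| $\beta<\alpha-\frac12$ | $\exp\{-(1+o(1))\lambda^2k^2/8\}$ |

Condition (2) covers only the first row. The lower bounds in the second and third rows are the main contribution.

Unrestricted tests attain the exponent $\lambda^2k^2/8$ whenever $\beta<\alpha/2$. Efficient tests therefore lose a factor $(p/k)^2$ in the exponent when
$$
\alpha-\tfrac12<\beta<\tfrac\alpha2\wedge(2\alpha-1).
$$
This interval is nonempty for every $\alpha\in(1/2,1)$. In particular, there is a computational barrier for $\alpha>2/3$, although the statistical and computational detection boundaries agree there.

### 1.3. Related works

Butucea and Ingster [7] found the statistical detection boundary. Goswami and Mukherjee [13] obtained sharp risk asymptotics on both sides of it, without computational constraints. Following Berthet and Rigollet [1] and Ma and Wu [18], Brennan, Bresler and Huleihel [4, 5] extended planted clique reductions to many models and noise distributions. In the Gaussian submatrix model, those detection lower bounds concern $\tau\to0$.

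The closest work is that of Bresler and Jiang [6]. They assume the partite planted clique hypothesis of Brennan and Bresler [3] and change the null distribution to match the total sum of the alternative. In our notation, they obtain hardness for $\lambda$ polynomially below $(\sqrt p/k)^{3/2}$. This gives a nontrivial recovery lower bound for $\alpha<3/4$ and leaves open the range up to the threshold $\sqrt p/k$ conjectured by Chen and Xu [9]. We adopt their idea of changing the null. Our null reaches $\sqrt p/k$, and for the class $\mathcal M(p,k,\lambda)$ it needs only the ordinary hypothesis.

Cai, Liang and Rakhlin [8] obtained a recovery lower bound at $\sqrt p/k$ over a larger noise class, in which the hard instances do not have independent Gaussian noise. For Gaussian noise, this threshold is known for low-degree polynomials [21, 22]. Li [17] derived it from the low-degree heuristic by excluding tests with very small Type I error.

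Sharp error probabilities for efficient tests have been studied in two other problems. For planted clique itself, Hirahara and Shimizu [15] and Nagda and Raghavendra [20] determined the optimal vanishing advantage. Moitra and Wein [19] treated the spiked Wigner model under a strengthened low-degree conjecture.

Several of our tools are borrowed. Lemma 3 uses the embedding reduction of [14, 15]. Lemma 4 combines the Gaussianization of [18, 4] with the diagonal planting of [5]. Applying a design matrix and then restoring isotropic noise is the rotation technique of [3]. The new ingredients are a sequence of noisy observations of the signal that lets the design be centered, and a prior whose posterior under these observations is nearly Poisson. The former is in the spirit of Bolthausen's iterative conditioning [2] and Eldan's stochastic localization [12].

### 1.4. Organization of the paper

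Section 2 gives the upper bounds, and Section 3 fixes the model of computation. Section 4 contains the main theorem and the reduction. Section 5 treats recovery and lists the remaining gaps. The lemmas are proved in Section 6.

### 1.5. Notation

The standard normal density, distribution function and tail are $\varphi$, $\Phi$ and $\overline\Phi$. The all-ones matrix is $J$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_\infty$ for the largest absolute entry. A standard Gaussian vector or matrix has independent $N(0,1)$ entries. The relation $X\approx X'$ means that the total variation distance between the laws tends to zero. Constants $C$ may depend on $\delta$, and inequalities are asserted for large $p$.

The Kullback–Leibler divergence is $\mathsf{KL}$. By data processing, every event $\mathcal A$ satisfies
$$
\mathbb Q(\mathcal A)\log\frac1{\mathbb P(\mathcal A)}\le \mathsf{KL}(\mathbb Q\|\mathbb P)+\log2. \tag{3}
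$$

## 2. Test statistics for submatrix detection

As in [18], algorithms receive the entrywise rounding $[X]_t=2^{-t}\lfloor2^tX\rfloor$, with $t=4\lceil\log_2p\rceil$. Put $T_{\rm lin}(X)=p^{-1}\sum_{i,j}X_{ij}$.

The linear test $\phi_{\rm lin}$ rejects if $T_{\rm lin}([X]_t)>\tau/2$. The spectral test $\phi_{\rm sp}$ computes $\|[X]_t\|$ to within $1/2$ and rejects if the result exceeds $\sqrt p+\lambda k/2$. Both run in polynomial time. The following bounds are standard.

**Lemma 1.** *We have*
$$
\mathcal E(\phi_{\rm lin})\le2\overline\Phi(\tau/2-p^{-3}),\qquad
2\overline\Phi(\lambda k/2)\le\mathcal E^*\le\Big(1+\tbinom pk^2\Big)\overline\Phi(\lambda k/2).
$$
*If $\lambda k\ge2\sqrt p+2$, then $\mathcal E(\phi_{\rm sp})\le2\exp\{-(\lambda k/2-\sqrt p-1)^2/2\}$.*

In particular, $\log\mathcal E^*\sim-\lambda^2k^2/8$ when $\lambda^2k\gg\log(p/k)$.

## 3. Discretized model and efficient maps

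A sequence of polynomial-time procedures is a randomized polynomial-time algorithm that may be told the parameters of the problem. These take $O(\log p)$ bits, or $O(\log N)$ bits for a graph on $N$ vertices. We describe reductions in real arithmetic and justify this as follows.

**Definition 1.** A randomized map $g$ from graphs to $\mathbb R^{p\times p}$ is *efficient* if, for every constant $C$, some polynomial-time algorithm $\hat g$ can be coupled with $g$ so that $\|\hat g(A)-g(A)\|_\infty\le p^{-C}$ with probability $1-o(1)$, uniformly in $A$.

**Lemma 2.** *Let $g$ be efficient, let $A$ be random, and let $c>0$ be a constant. Suppose that each entry of $g(A)$ has a density bounded by $p^c$, and that $\|g(A)\|_\infty\le p^c$ with probability $1-o(1)$. Then a polynomial-time algorithm with input $A$ outputs $[g(A)]_t$ with probability $1-o(1)$, under a suitable coupling.*

## 4. Complexity theoretic limits

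The planted clique problem $\mathsf{PC}(N,\kappa)$ concerns a graph $A$ on $N$ vertices. Under $H_0^G$, its edges are independent fair coins. Under $H_1^G$, a uniformly chosen set of $\kappa$ vertices is then made into a clique. We assume Hypothesis 1 of [18].

**Hypothesis 1.** If $\limsup\log\kappa_N/\log N<1/2$, then the Type I+II error of every sequence of polynomial-time tests for $\mathsf{PC}(N,\kappa_N)$ has limit inferior at least $2/3$.

**Theorem 1.** *Assume Hypothesis 1 and (1). Suppose that, for some constant $\delta>0$,*
$$
\lambda\le\frac{p^{1/2-\delta}}k\quad\text{and}\quad\limsup\lambda\sqrt{\log p}\le\frac13. \tag{4}
$$
*Then every sequence of polynomial-time tests satisfies*
$$
\mathcal E(\phi_p)\ge2\overline\Phi\Big(\frac\tau2+o(1+\tau)\Big), \tag{5}
$$
*and $\phi_{\rm lin}$ attains this bound. If instead $\lambda k/\sqrt p\to\infty$, then*
$$
\log\mathcal E(\phi_{\rm sp})\sim\log\mathcal E^*\sim-\lambda^2k^2/8.
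$$

Condition (2) gives $(\lambda k)^{2+\delta}\le\lambda k^{2+\delta}\le p$, so it implies (4) with another $\delta$. Theorem 1 thus contains the lower bound of [18], with $1$ in place of $2/3$.

**Corollary 1.** *Assume Hypothesis 1 and (1), and let $k\ge p^{1/2+\varepsilon}$ for a constant $\varepsilon>0$. For every sequence $\lambda$, the optimal polynomial-time risk is $2\overline\Phi(\tau/2)+o(1)$. In particular, a polynomial-time test with vanishing risk exists if and only if $\lambda k^2/p\to\infty$.*

Indeed, (4) holds along subsequences with $\tau$ bounded, and Lemma 1 covers subsequences with $\tau\to\infty$. The factor $k^\delta$ in (2) was attributed in [18] to the polynomial slack in Hypothesis 1. Corollary 1 removes it in this range without strengthening the hypothesis.

We use the hypothesis through the following amplified form.

**Lemma 3.** *Assume Hypothesis 1. Along any sequence with $N\to\infty$ and $\limsup\log\kappa/\log N<1/2$, polynomial-time tests $\psi$ satisfy*
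$$
\mathbb P_{H_1^G}\{\psi=1\}-\mathbb P_{H_0^G}\{\psi=1\}\to0.
$$

### 4.1. Randomized reduction

We map $H_1^G$ to a mixture of alternatives. We map $H_0^G$ to a law whose divergence from a constant shift of $\mathbb P_0$ is $o(1+\tau^2)$. This divergence may be polynomially large, but it is negligible on the scale of the error exponent.

The mean matrix will be $\lambda uv^\top$. The construction rests on the identity
$$
uv^\top=(u-a)(v-b)^\top+ub^\top+av^\top-ab^\top. \tag{6}
$$
If $a$ and $b$ are the conditional means of $u$ and $v$, the clique can supply the first term almost up to the spectral threshold. The cross terms can be built from noisy observations of $u$ and $v$, which we call *hints*. However, hints change the conditional means and so create new cross terms. These are polynomially smaller than the old ones, so a bounded number of rounds suffices.

In this subsection, assume (1), (4) and $\lambda\ge p^{-2}$. We may take $\delta<1/2$. Set
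$$
N=\lfloor p/3\rfloor,\qquad\kappa=k\wedge\lfloor p^{(1-\delta)/2}\rfloor,\qquad\mu_*=\frac{\log2}{2\sqrt{\log p}}.
$$

**Step 1 (Gaussianization).** Apply the map of the next lemma to the graph $A$.

**Lemma 4.** *For $0<\mu\le\mu_*$, there is an efficient map $A\mapsto Y\in\mathbb R^{p\times p}$ such that $Y\approx Z$ under $H_0^G$ and $Y\approx\mu xx^\top+Z$ under $H_1^G$. Here $x$ is the indicator of a uniform $\kappa$-subset of $[p]$, independent of the standard Gaussian matrix $Z$.*

If $\kappa=k$, take $\mu=\lambda$ and output $Y$. This is allowed because $1/3<(\log2)/2$. Otherwise, take $\mu=\mu_*$ and continue with the parameters
$$
s=\nu^{3/4},\qquad m=\lceil\log p\rceil,\qquad L=\lceil1/\delta\rceil,\qquad\sigma^2=\frac1{2L+1},
$$
$$
s_*^2=\sum_{j=1}^Ls^{2j},\qquad\eta=\Big(s+\frac kp+\frac1{\sqrt k}\Big)^{1/2},\qquad\rho=(1+\eta)\frac kp.
$$
Every draw below uses fresh randomness.

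**Step 2 (Hints).** Draw $u,v\in\{0,\dots,m\}^p$ with independent coordinates, each taking the value $n$ with probability proportional to
$$
\rho^ne^{s_*^2n^2/2}/n!. \tag{7}
$$
With standard Gaussian vectors $g_j,\tilde g_j$, form the hints
$$
y_j=s^ju+g_j,\qquad z_j=s^jv+\tilde g_j,\qquad1\le j\le L,
$$
and write $\mathcal H$ for their collection. Set $a_{-1}=b_{-1}=0$. For $0\le j\le L$, define coordinatewise
$$
a_j=\rho\exp\Big(\sum_{l=1}^js^ly_l\Big),\qquad b_j=\rho\exp\Big(\sum_{l=1}^js^lz_l\Big).
$$
The remaining steps use $u$ and $v$ only through $\mathcal H$.

**Step 3 (Embedding).** Given $\mathcal H$, draw $p\times p$ matrices with independent entries
$$
F_{il}\sim\text{Poisson}(a_{L,i}/\kappa),\qquad\tilde F_{il}\sim\text{Poisson}(b_{L,i}/\kappa).
$$
Let $D=F-\mathbb E[F\mid\mathcal H]$ and $\tilde D=\tilde F-\mathbb E[\tilde F\mid\mathcal H]$. On matrices with the Frobenius inner product, define the operator
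$$
\Gamma(M)=(\lambda/\mu)\,DM\tilde D^\top.
$$
As a safeguard, replace $\Gamma$ by zero if its norm exceeds $\sigma/2$. With a standard Gaussian matrix $G_0$, set
$$
W=\Gamma(Y)+(\sigma^2I-\Gamma\Gamma^*)^{1/2}(G_0).
$$

**Step 4 (Completion).** For $1\le j\le L$, let
$$
c_j=\lambda s^{-j}(b_{j-1}-b_{j-2}),\qquad d_j=\lambda s^{-j}(a_{j-1}-a_{j-2}).
$$
As a safeguard, replace any of these vectors by zero if its norm exceeds $\sigma/2$. With standard Gaussian matrices $G_j,\tilde G_j$, set
$$
B=\sum_{j=1}^L\Big[y_jc_j^\top+G_j(\sigma^2I-c_jc_j^\top)^{1/2}+d_jz_j^\top+(\sigma^2I-d_jd_j^\top)^{1/2}\tilde G_j\Big]-\lambda a_Lb_L^\top.
$$
The output is $g(A)=W+B$.

The next two lemmas analyze Steps 2–4. Write $\bar u=\mathbb Eu$ and $\bar v=\mathbb Ev$. Let $\bar{\mathcal H}$ denote hints generated from $(\bar u,\bar v)$ in place of $(u,v)$. Let $\Omega$ be the event that every coordinate of every hint is at most $m$ in absolute value. Since $sm\le1$, we have $\mathbb P(\Omega^c)\le2Lp\,e^{-(m-1)^2/2}\to0$.

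**Lemma 5.** *The construction has the following properties.*

(i) *$\|\bar u\|_\infty\le Ck/p$. On $\Omega$, $\|a_L-\bar u\|_\infty\le Cmsk/p$ and $\|a_j-a_{j-1}\|_\infty\le Cms^jk/p$ for $0\le j\le L$. The same bounds hold for $\bar v$ and $b_j$.*

(ii) *$\mathsf{KL}(\mathcal H\|\bar{\mathcal H})\le Cs^4k^2/p$.*

(iii) *For every possible clique indicator $x$, $Dx=Fx-a_L$ and $\tilde Dx=\tilde Fx-b_L$. Moreover, $(\mathcal H,Fx,\tilde Fx)\approx(\mathcal H,u,v)$, uniformly in $x$.*

(iv) *With probability $1-o(1)$, $\|D\|\vee\|\tilde D\|\le m^2\sqrt{k/\kappa}$.*

(v) *With probability $1-o(1)$, each of $u$ and $v$ has at least $k$ nonzero coordinates and has sum at most $(1+2\eta)k$.*

**Lemma 6.** *Under $H_1^G$, $g(A)\approx\lambda uv^\top+Z$, with $Z$ standard Gaussian and independent of $(u,v)$. Under $H_0^G$, $g(A)\approx\mathbb Q$ for a law satisfying*
$$
\mathsf{KL}(\mathbb Q\|\mathbb P_{\lambda\bar u\bar v^\top})\le C\nu\tau^2+o(1).
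$$
*These conclusions hold for any law of $(u,v)$ on $[0,m]^{2p}$, any $a_j,b_j$ determined by the first $j$ rounds of hints, any law of $(F,\tilde F)$ given $\mathcal H$, and any law of $x$ in Step 1, provided that (i)–(iv) hold.*

**Remark 1 (Computational complexity of the reduction).** Realize each scalar draw by inverting its distribution function at a uniform variable. Suppose that this function is known to accuracy $p^{-C'}$ on a grid of mesh $p^{-C}$ in $[-p^2,p^2]$. Then the grid cell of a draw in this range is identified correctly, except with probability $O(p^{C+2-C'})$. All our distribution functions can be evaluated to such accuracy in polynomial time, and there are $O(p^2)$ draws. Thus, with probability $1-o(1)$, all discrete draws are reproduced exactly, and all continuous draws to any prescribed inverse polynomial accuracy.

On $\Omega$ and the event in (iv), the norms tested by the safeguards tend to zero, by (10) below. With probability $1-o(1)$, all numbers are polynomially bounded. The remaining work is a bounded number of matrix sums and products, coordinatewise exponentials of bounded numbers, and square roots of matrices with spectrum in $[3\sigma^2/4,\sigma^2]$. The square roots are given by a geometrically convergent binomial series. Each operation magnifies errors by at most a polynomial factor, so $g$ is efficient.

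**Theorem 2.** *Assume (1), (4) and $\lambda\ge p^{-2}$. There are an efficient map $g$, a prior $\pi$ on $\mathcal M(p,k,\lambda)$, a law $\mathbb Q$, and numbers $\bar\tau=(1+o(1))\tau$ and $0\le\omega\le C\lambda k^2/p^2$ with the following properties.*

(a) *Under $H_1^G$, $g(A)\approx\mathbb P_\pi=\int\mathbb P_\theta\,\pi(d\theta)$. Every $\theta$ in the support of $\pi$ has $T_{\rm lin}(\theta)\le\bar\tau$.*

(b) *Under $H_0^G$, $g(A)\approx\mathbb Q$, and $\mathsf{KL}(\mathbb Q\|\mathbb P_{\omega J})=o(1+\tau^2)$.*

*Proof.* If $\kappa=k$, use Lemma 4, with $\pi$ the law of $\lambda xx^\top$, $\mathbb Q=\mathbb P_0$, $\omega=0$ and $\bar\tau=\tau$.

Otherwise, let $\pi$ be the law of $\lambda uv^\top$ conditioned on the event in Lemma 5(v). It is supported on $\mathcal M(p,k,\lambda)$ because $u$ and $v$ have nonnegative integer coordinates. Take $\bar\tau=(1+2\eta)^2\tau$ and $\omega=\lambda(\mathbb Eu_1)^2$. Both claims follow from Lemma 6, since the event has probability $1-o(1)$ and $\nu\to0$. ∎

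### 4.2. Proof of Theorem 1

The claims about $\phi_{\rm lin}$, $\phi_{\rm sp}$ and $\mathcal E^*$ follow from Lemma 1. For (5), we may assume $\lambda\ge p^{-2}$. Indeed, raising $\lambda$ to $p^{-2}$ shrinks the alternative, preserves (4) with $\delta<1/2$, and changes $\tau$ by at most $1/p$.

The risk may be far smaller than the total variation errors in Theorem 2. We therefore first factor out the contribution of the total sum. Let
$$
w(r)=\varphi(r)\wedge\varphi(r-\bar\tau),\qquad\text{so that}\qquad\int w=2\overline\Phi(\bar\tau/2).
$$
Draw $\xi$ independently with density proportional to $w$, and define
$$
K(X)=X+(\xi-T_{\rm lin}(X))J/p,\qquad\psi(X)=\phi_p([K(X)]_t).
$$
Under $\mathbb P_\theta$, the statistic $T_{\rm lin}(X)$ is $N(T_{\rm lin}(\theta),1)$ and is independent of $X-T_{\rm lin}(X)J/p$. If $0\le T_{\rm lin}(\theta)\le\bar\tau$, its density is at least $w$ everywhere. For such $\theta$ and $i=0,1$, it follows that
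$$
\mathbb P_\theta\{\phi_p=i\}\ge2\overline\Phi(\bar\tau/2)\,\mathbb P_\theta\{\psi=i\}.
$$
Writing $e_0=\mathbb P_0\{\psi=1\}$ and $e_1=\mathbb P_\pi\{\psi=0\}$, we obtain
$$
\mathcal E(\phi_p)\ge2\overline\Phi(\bar\tau/2)(e_0+e_1). \tag{8}
$$

Next we apply the reduction. The variable $\xi$ is symmetric about $\bar\tau/2$, and
$$
\mathbb P\{|\xi-\bar\tau/2|>r\}=\overline\Phi(\bar\tau/2+r)/\overline\Phi(\bar\tau/2).
$$
Since $\bar\tau\le p$, this ratio can be evaluated using polynomially many bits, and the density of $\xi$ is $O(p)$. Hence $K\circ g$ is efficient and satisfies the conditions of Lemma 2. Up to an $o(1)$ error, $\psi\circ g$ is therefore a polynomial-time test for $\mathsf{PC}(N,\kappa)$.

Lemma 3 and Theorem 2 give the first identity below. The second holds because $K(X+\omega J)=K(X)$:
$$
\mathbb Q\{\psi=1\}=1-e_1+o(1),\qquad\mathbb P_{\omega J}\{\psi=1\}=e_0. \tag{9}
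$$

It suffices to prove (5) along subsequences on which $\tau$ is bounded or tends to infinity. Put $\Lambda=\mathsf{KL}(\mathbb Q\|\mathbb P_{\omega J})$.

If $\tau$ is bounded, then $\Lambda\to0$. Pinsker's inequality and (9) give $e_0+e_1\to1$, and (8) gives (5).

If $\tau\to\infty$, then either $e_1\ge1/2$ or $\mathbb Q\{\psi=1\}\ge1/3$. In the latter case, (3) gives $e_0\ge e^{-3\Lambda}/8$. In both cases $e_0+e_1\ge e^{-o(\tau^2)}$. By (8),
$$
\mathcal E(\phi_p)\ge\exp\{-(1+o(1))\tau^2/8\},
$$
which is (5) in this regime. ∎

## 5. Discussion

### 5.1. Support recovery

The statistical rate for recovering $(U,V)$ is $\lambda\asymp\sqrt{\log(p)/k}$ [16]. Ma and Wu [18, Section 5.1] asked whether it can be attained efficiently when $\alpha>2/3$. The answer is negative for every $\alpha<1$.

**Theorem 3.** *Assume Hypothesis 1 and (1). Suppose that $\lambda k\to\infty$, that $\lambda\le p^{1/2-\delta}/k$ for a constant $\delta>0$, and that $\limsup\lambda\sqrt{\log p}\le1/6$. For every polynomial-time estimator with $|\hat U|=|\hat V|=k$ and every $\varepsilon>0$,*
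$$
\inf_{\theta\in\mathcal M(p,k,\lambda)}\mathbb P_\theta\big\{|\hat U\cap U|\wedge|\hat V\cap V|\ge\varepsilon k\big\}\to0.
$$

*Proof.* We validate the estimate on an independent copy, as in [11, 17]. Apply Theorem 2 with $(2\lambda,\delta/2)$ in place of $(\lambda,\delta)$. Given $X$ and an independent standard Gaussian matrix $G$, set
$$
X_1=\tfrac12X+\tfrac{\sqrt3}2G,\qquad X_2=\tfrac{\sqrt3}2X-\tfrac12G.
$$
Under $\mathbb P_\theta$, these are independent, with laws $\mathbb P_{\theta/2}$ and $\mathbb P_{\sqrt3\theta/2}$. Compute $(\hat U,\hat V)$ from $[X_1]_t$, and reject if
$$
\frac1k\sum_{i\in\hat U,\,j\in\hat V}([X_2]_t)_{ij}>\varepsilon^2\lambda k.
$$
Given $\theta$ and $X_1$, this statistic is normal with variance one, up to a rounding error of at most one.

Under $\mathbb P_{\omega J}$, its mean is at most $\omega k=o(\lambda k)$. The rejection probability is thus at most $\exp(-\varepsilon^4\lambda^2k^2/3)$. Since $1+\tau^2=o(\lambda^2k^2)$, (3) shows that the rejection probability under $\mathbb Q$ tends to zero. By Lemmas 2 and 3, it also tends to zero under $\mathbb P_\pi$.

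Under $\mathbb P_\pi$, whenever both overlaps are at least $\varepsilon k$, the conditional mean is at least $\sqrt3\varepsilon^2\lambda k$. The test then rejects with probability $1-o(1)$. Hence the overlap event has vanishing probability. Finally, $\theta/2\in\mathcal M(p,k,\lambda)$ for every $\theta$ in the support of $\pi$. ∎

Conversely, thresholding the row and column sums at $\lambda k/2$ recovers $(U,V)$ exactly, with error probability at most $2p\overline\Phi(\nu/2-o(1))$. This vanishes when $\lambda\ge3\sqrt{p\log p}/k$. For $\alpha>1/2$, the computational boundary for recovery is therefore $\beta=\alpha-1/2$.

### 5.2. Planted dense subgraph

The matrices in the support of our prior, like those in [18], need not be constant on $U\times V$. Under the hypothesis used by Bresler and Jiang [6], the construction also yields a constant principal submatrix.

**Hypothesis 2** ([3]). Split the $N$ vertices into $\kappa$ known parts of equal size, and let the planted clique contain one uniform vertex from each part. If $\limsup\log\kappa/\log N<1/2$, then the Type I+II error of every sequence of polynomial-time tests has limit inferior at least $1$.

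Fix $\zeta\in\mathbb R$ and let $U$ be a uniform $k$-subset of $[p]$. Consider the graph on $[p]$ whose edges appear independently, with probability $\Phi(\zeta+\lambda)$ inside $U$ and $\Phi(\zeta)$ elsewhere. For small $\lambda$, the two probabilities differ by $\Theta(\lambda)$. The next result gives the constant-density case of the recovery conjecture of [9, 6].

**Theorem 4.** *Assume Hypothesis 2. Suppose that $\sqrt p\le k=o(p)$, that $\lambda k\to\infty$, and that $\lambda\le p^{1/2-\delta}/k$ for a constant $\delta>0$. Then every polynomial-time estimator $\hat U$ of size $k$ has $|\hat U\cap U|/k\to0$ in probability.*

*Proof.* Use the parameters of Section 4.1 for $(2\lambda,\delta/2)$, with the following changes to Steps 1–3.

*Step 1.* Split $[p]$ into $\kappa$ parts of size $r=\lfloor p/\kappa\rfloor$ or $r+1$. Start from a partite instance with parts of size $\lfloor r/3\rfloor$. As shown in Section 6.4, Lemma 4 then holds with $x$ containing one uniform index from each part.

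*Step 2.* Separately, split $[p]$ into $k$ cells of size $\lfloor p/k\rfloor$ or $\lceil p/k\rceil$. Let $u=v$ indicate one uniform index from each cell, and generate the hints as before. On each cell, let $a_j=b_j$ be the probability vector proportional to $\exp\{\sum_{l\le j}s^l(y_l+z_l)\}$. By Bayes' rule, the cells are independent given $\mathcal H$, and $a_L$ gives their posterior laws.

*Step 3.* Assign the cells to the parts, at most $\lceil k/\kappa\rceil$ to each. For each column $l$ and each cell assigned to the part containing $l$, independently draw an index $i$ in that cell from $a_L$ and set $F_{il}=1$. All other entries are zero. Take $\tilde F=F$.

We check (i)–(iv) of Lemma 5.

- For (i), $a_0=\bar u$ has entries at most $2k/p$. On $\Omega$, each coordinate of $a_j/a_{j-1}$ lies between $e^{-4ms^j}$ and $e^{4ms^j}$ for $j\ge1$.
- For (ii), apply (11) below to a cell of size $n$. The inner product is $2s_*^2(\mathbf 1\{i=i'\}-1/n)$, with $i,i'$ independent and uniform. The cell contributes at most $4s_*^4/n$, and there are $k$ cells.
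- Property (iii) holds with equality in law, because $x$ selects one column from each part.
- For (iv), given $\mathcal H$, $D$ is a sum of independent centered matrices of norm at most $\sqrt2$, one for each draw. On $\Omega$, the variance parameter in (12) below is at most $(r+1)\|a_L\|_\infty\vee\lceil k/\kappa\rceil\le Ck/\kappa$. Thus (13) applies.

The map is efficient by Remark 1. By Lemma 6, its planted output is close to $2\lambda uu^\top+Z$. Its null output is close to a law with divergence $o(1+\tau^2)$ from $\mathbb P_{2\lambda\bar u\bar u^\top}$, whose mean entries are $O(\lambda k^2/p^2)$.

Now repeat the proof of Theorem 3, with Hypothesis 2 in place of Lemma 3. To estimate the support from $X_1$, join $i<j$ when $(X_1)_{ij}+\zeta\ge0$, and relabel the vertices uniformly at random. Lemma 2, applied to $X_1+\zeta J$, justifies this step in finite precision. When $X_1=\lambda uu^\top+Z$, the resulting graph has exactly the stated law. Run the estimator, undo the relabeling, and take $\hat V=\hat U$. ∎

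### 5.3. Remaining gaps

Two windows remain open. The first is $p^{1/2-o(1)}\le\lambda k\le O(\sqrt p)$, around the second transition. The second is the logarithmic window $1/\sqrt{\log p}\lesssim\lambda\lesssim\sqrt{\log p}$ for $k\le\sqrt p$, already present in [18]. We have narrowed it only by a constant factor.

## 6. Proofs

### 6.1. Proof of Lemma 1

Rounding changes $T_{\rm lin}$ and the operator norm by at most $p2^{-t}\le p^{-3}$. The statistic $T_{\rm lin}(X)$ is normal with variance one. Its mean is zero under the null and at least $\tau$ under the alternative, which gives the first bound.

The lower bound on $\mathcal E^*$ is the optimal error against a single $\theta$ with $\|\theta\|_F=\lambda k$. For the upper bound, reject when some $k\times k$ submatrix has sum above $\lambda k^2/2$, and use a union bound.

For the spectral test, $\mathbb P\{\|Z\|>2\sqrt p+r\}\le e^{-r^2/2}$ for $r\ge0$ [10, Theorem II.13]. Under the alternative, $\|X\|$ is at least $1/k$ times the sum over a fixed $k\times k$ part of the support. That variable is normal with variance one and mean at least $\lambda k$. Take $r=\lambda k/2-\sqrt p-1$ in both tail bounds. ∎

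### 6.2. Proof of Lemma 2

The probability that some entry of $g(A)$ lies within $p^{-C}$ of $2^{-t}\mathbb Z$ is at most $o(1)+O(p^{2+2c-C}2^t)$. This tends to zero when $C>2c+6$. Outside this event, an entrywise error of $p^{-C}$ does not change the rounding. ∎

### 6.3. Proof of Lemma 3

Suppose the conclusion fails. Along a subsequence, the two probabilities then converge to limits at distance $\varepsilon>0$. Fix an integer $r>14/\varepsilon^2$ and put $N_0=\lfloor N/r\rfloor$.

Given an instance $A_0$ of $\mathsf{PC}(N_0,\kappa)$, add $N-N_0$ vertices with fair-coin edges, relabel uniformly, and run $\psi$. The padded graph is exactly an instance of $\mathsf{PC}(N,\kappa)$ under the same hypothesis. Let $f(A_0)$ be the conditional probability of output $1$.

We claim that $\operatorname{Var}f(A_0)\le1/(4r)$. By symmetry, fix the clique $S$, taking $S=\varnothing$ under the null. Let $A$ be the corresponding graph on $[N]$, and let $\bar\psi(A)$ be the probability of output $1$ after uniform relabeling. Choose disjoint sets $I_1,\dots,I_r\subset[N]\setminus S$ of size $N_0-|S|$.

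The induced graphs $A[S\cup I_i]$ are independent. Each variable $\mathbb E[\bar\psi(A)\mid A[S\cup I_i]]$ has the law of $f(A_0)$. After centering, these variables are projections of $\bar\psi(A)$ onto mutually orthogonal subspaces. Their variances therefore sum to at most $\operatorname{Var}\bar\psi(A)\le1/4$, which proves the claim.

The average of $r$ independent runs on $A_0$ thus has variance at most $1/(2r)$. Threshold it at a fixed rational near the midpoint of the two limits. By Chebyshev's inequality, the Type I+II error is eventually at most $9/(r\varepsilon^2)<2/3$. Thin the subsequence so that the values of $N_0$ are distinct, and use $\kappa=1$ at all other sizes. This contradicts Hypothesis 1. ∎

### 6.4. Proof of Lemma 4

$1^\circ$ We first supply a diagonal. Choose $I\subset[p]$ by fair coins. With probability $1-o(1)$, $|I|\ge N$; otherwise output zero. Place the vertices of $A$ in $I$ by a uniform injection, and fill the other off-diagonal pairs with fair coins. Use the indicator of $I$ as the diagonal, and call the resulting symmetric matrix $\tilde A$.

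Under $H_0^G$, the entries on and above the diagonal are independent fair coins, up to $o(1)$ in total variation.

Under $H_1^G$, compare $\tilde A$ with an ideal symmetric matrix that has ones on $S\times S$, for a uniform $\kappa$-set $S$, and fair coins elsewhere. Given the diagonal, the two laws agree: $S$ is uniform within $I$, and the remaining off-diagonal entries are fair coins. The $\chi^2$-divergence of the ideal diagonal from the uniform one is
$$
\mathbb E\,2^{|S\cap S'|}-1\le\sum_{j\ge1}\binom\kappa j\Big(\frac\kappa p\Big)^j\le e^{\kappa^2/p}-1\to0,
$$
where $S'$ is an independent copy of $S$.

For the partite instance of Section 5.2, inject each input part into the intersection of $I$ with the corresponding part of $[p]$. This is possible except with probability at most $\kappa e^{-r/18}$, by Hoeffding's inequality. The same argument applies, with $\mathbb E\,2^{|S\cap S'|}\le(1+1/r)^\kappa\to1$.

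$2^\circ$ Put $\mu_0=\sqrt2\mu$ and $\epsilon_0=\int(\varphi(y-\mu_0)-2\varphi(y))_+\,dy$. Since $\mu\le\mu_*$,
$$
\epsilon_0\le\overline\Phi\Big(\frac{\log2}{\mu_0}-\frac{\mu_0}2\Big)\le\frac12\exp\Big(-\log p+\frac{\log2}2\Big)\le\frac1p.
$$
Define the probability densities
$$
f_0(y)=\frac{(2\varphi(y)-\varphi(y-\mu_0))_+}{1+\epsilon_0},\qquad f_1=2\varphi-f_0.
$$
Their average is $\varphi$. Also $f_1(y)\ge2\varphi(y)\wedge\varphi(y-\mu_0)$, so $f_1$ is within $\epsilon_0$ of $N(\mu_0,1)$ in total variation.

For $i\le j$, draw $H_{ij}$ independently from $f_{\tilde A_{ij}}$. Fair coins become exactly standard normal. The planted entries become $N(\mu_0,1)$, at a total cost of at most $\kappa^2/p\to0$.

Finally, with independent standard normal $G_{ij}$, set
$$
Y_{ij}=\frac{H_{ij}+G_{ij}}{\sqrt2}\quad(i\le j),\qquad Y_{ji}=\frac{H_{ij}-G_{ij}}{\sqrt2}\quad(i<j).
$$
For Gaussian $H_{ij}$, these entries are independent, with variance one and the required means. Efficiency follows from the first paragraph of Remark 1. ∎

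### 6.5. Proof of Lemma 5

Since $p^{-2}\le s\le p^{-3\delta/4}$, both $sm^c$ and $p^c/m!$ tend to zero for every fixed $c$. Hence $e^{s_*^2n^2/2}=1+O(s)$ for $n\le m$. The probabilities in (7) are thus $1+O(s)$ times those of $\text{Poisson}(\rho)$, uniformly on $\{0,\dots,m\}$. Consequently,
$$
\mathbb Eu_1=\rho(1+O(s)),\qquad\mathbb Eu_1^2=O(\rho),\qquad\mathbb P\{u_1\ge1\}=\rho(1+O(s+\rho)).
$$

*Part (v).* The support size and the sum of $u$ both have mean $(1+\eta+O(\eta^2))k$ and variance $O(k)$. Since $\eta\to0$ and $\eta^2k\ge\sqrt k$, Chebyshev's inequality gives the claim. The same applies to $v$.

*Part (i).* On $\Omega$, $\|\sum_{l\le j}s^ly_l\|_\infty\le2sm\to0$. The mean value theorem gives $\|a_j-a_{j-1}\|_\infty\le2\rho ms^j$ for $j\ge1$. The case $j=0$ is immediate. Summing over $j\ge1$ and using $\mathbb Eu_1=\rho(1+O(s))$ bounds $a_L-\bar u$.

We record a consequence of (i) and (iv). On $\Omega$ and the event in (iv), respectively, the norms tested by the safeguards satisfy
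$$
\|c_j\|\vee\|d_j\|\le\frac{Cm\nu}s=Cm\nu^{1/4}\to0,\qquad
\|\Gamma\|\le\frac{m^4\lambda k}{\mu\kappa}\le Cm^5p^{-\delta/2}\to0. \tag{10}
$$

*Part (ii).* Let $h$ be a centered random vector and $h'$ an independent copy, with $|\langle h,h'\rangle|\le1$. Let $G$ be an independent standard Gaussian vector. Bounding $\mathsf{KL}$ by $\chi^2$ and using $e^y\le1+y+y^2$ for $|y|\le1$ gives
$$
\mathsf{KL}(h+G\|G)\le\mathbb Ee^{\langle h,h'\rangle}-1\le\mathbb E\langle h,h'\rangle^2. \tag{11}
$$
For $h=(s^j(u_i-\bar u_i))_{j\le L}$, the right side is $s_*^4(\operatorname{Var}u_i)^2\le Cs^4\rho^2$. Sum over the $2p$ independent coordinates.

*Part (iii).* The two identities hold because $x$ has exactly $\kappa$ ones. As a function of the value $u_i=n$, the likelihood of the hints is proportional to
$$
\exp\Big(n\sum_js^jy_{j,i}-s_*^2n^2/2\Big).
$$
Its quadratic term cancels the one in (7). The posterior coordinates are therefore independent, with probabilities proportional to $a_{L,i}^n/n!$ on $\{0,\dots,m\}$, and similarly for $v$.

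Given $\mathcal H$, the coordinates of $Fx$ and $\tilde Fx$ are independent Poisson variables with means $a_L$ and $b_L$. The two conditional laws differ only by the truncation at $m$. On $\Omega$, all means are at most one. The total variation distance is therefore at most $\mathbb P(\Omega^c)+2p/m!\to0$.

*Part (iv).* We use the matrix Bernstein inequality [23, Theorem 1.6]. For independent centered $p\times p$ matrices $M_l$ with $\|M_l\|\le R_0$, it states that
$$
\mathbb P\Big\{\Big\|\sum_lM_l\Big\|\ge y\Big\}\le2p\exp\Big(-\frac{y^2/2}{V_0+R_0y/3}\Big), \tag{12}
$$
where $V_0=\|\sum_l\mathbb EM_lM_l^\top\|\vee\|\sum_l\mathbb EM_l^\top M_l\|$. If $R_0\le\sqrt2$ and $V_0\le Ck/\kappa$, then, since $k\ge\kappa$,
$$
\mathbb P\Big\{\Big\|\sum_lM_l\Big\|>m^2\sqrt{k/\kappa}\Big\}\le2pe^{-m^2/2}\to0. \tag{13}
$$

Condition on hints in $\Omega$. Replace each Poisson entry of $F$ by a sum of $n$ independent, identically distributed Bernoulli variables with the same total mean. The centered matrix is then a sum as above, with $R_0=1$ and $V_0\le p\|a_L\|_\infty/\kappa\le Ck/\kappa$. The event in (13) is open, so the bound passes to the weak limit as $n\to\infty$. The same argument applies to $\tilde D$. ∎

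### 6.6. Proof of Lemma 6

$1^\circ$ *Decomposition of $B$.* For $u',v'\in[0,m]^p$, define
$$
\begin{aligned}
\Xi(u',v')={}&\sum_{j=1}^L\big[(y_j-s^ju')c_j^\top+G_j(\sigma^2I-c_jc_j^\top)^{1/2}\big]\\
&+\sum_{j=1}^L\big[d_j(z_j-s^jv')^\top+(\sigma^2I-d_jd_j^\top)^{1/2}\tilde G_j\big].
\end{aligned}
$$
Suppose that the hints are generated from the fixed pair $(u',v')$. Condition on all hints and matrices $G_l,\tilde G_l$ from rounds $l<j$. Then $c_j$ and $d_j$ are fixed, while $y_j-s^ju'$ and $z_j-s^jv'$ are independent standard Gaussian vectors.

The first bracket has independent centered Gaussian rows with covariance $c_jc_j^\top+(\sigma^2I-c_jc_j^\top)=\sigma^2I$. The second has independent columns with the same law, and is independent of the first. These conditional laws do not depend on the past. Hence all $2L$ brackets are independent, and
$$
\Xi(u',v')\text{ has independent }N(0,2L\sigma^2)\text{ entries when the hints come from }(u',v'). \tag{14}
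$$

On $\Omega$, (10) shows that no $c_j$ or $d_j$ is replaced by zero. The sums telescope to $\sum_js^jc_j=\lambda b_{L-1}$ and $\sum_js^jd_j=\lambda a_{L-1}$. By (6), on $\Omega$ and for every $(u',v')$,
$$
B=\Xi(u',v')+\lambda u'v'^\top-\lambda(u'-a_L)(v'-b_L)^\top-R(u',v'), \tag{15}
$$
where
$$
R(u',v')=\lambda u'(b_L-b_{L-1})^\top+\lambda(a_L-a_{L-1})v'^\top.
$$
Property (i) and $s^L\le p^{-3/4}$ give
$$
\|R(u',v')\|_F\le Cm^2\lambda ks^L\le Cm^2p^{-1/4}. \tag{16}
$$

$2^\circ$ *The planted case.* Replace $Y$ by $\mu xx^\top+Z$, at a cost of $o(1)$. Given all variables other than $Z$ and $G_0$, the matrix $W$ is Gaussian with covariance $\sigma^2I$. Thus
$$
g(A)\approx B+\mu\Gamma(xx^\top)+\sigma Z_0,
$$
where $Z_0$ is standard Gaussian and independent of those variables. By (10) and (iii), with probability $1-o(1)$,
$$
\mu\Gamma(xx^\top)=\lambda(Fx-a_L)(\tilde Fx-b_L)^\top.
$$
The matrix $B$ depends only on $\mathcal H$ and on independent Gaussian matrices. So (iii) lets us replace $(Fx,\tilde Fx)$ by $(u,v)$, at a further cost of $o(1)$. Applying (15) with $(u',v')=(u,v)$ yields
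$$
g(A)\approx\lambda uv^\top+\Xi(u,v)+\sigma Z_0-R(u,v)\mathbf 1_\Omega.
$$
Shifting $\sigma Z_0$ by a fixed matrix $R$ changes its law by at most $\|R\|_F/\sigma$ in total variation. Conditioning on the other variables and using (16), we may drop the last term. By (14), given $(u,v)$, the matrix $\Xi(u,v)+\sigma Z_0$ has independent centered normal entries of variance $(2L+1)\sigma^2=1$. This proves the first claim.

$3^\circ$ *The null case.* Now $g(A)\approx B+\sigma Z_0$. Define the following function of the hints:
$$
\Delta=\big[\lambda(\bar u-a_L)(\bar v-b_L)^\top+R(\bar u,\bar v)\big]\mathbf 1_\Omega.
$$
By (i) and (16),
$$
\|\Delta\|_F\le\lambda p\,(Cmsk/p)^2+o(1)\le Cm^2s^2\tau+o(1).
$$
Let $\mathbb Q$ be the law of
$$
\lambda\bar u\bar v^\top+\Xi(\bar u,\bar v)+(\sigma Z_0-\Delta). \tag{17}
$$
Equation (15) with $(u',v')=(\bar u,\bar v)$ shows that $g(A)\approx\mathbb Q$.

The matrix (17) is a function of the triple $(\mathcal H,(G_j,\tilde G_j)_{j},\sigma Z_0-\Delta)$. By (14), the same function applied to $(\bar{\mathcal H},(G_j,\tilde G_j)_j,\sigma Z_0)$ has law $\mathbb P_{\lambda\bar u\bar v^\top}$. Data processing, the chain rule and (ii) give
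$$
\mathsf{KL}(\mathbb Q\|\mathbb P_{\lambda\bar u\bar v^\top})
\le\mathsf{KL}(\mathcal H\|\bar{\mathcal H})+\frac{\mathbb E\|\Delta\|_F^2}{2\sigma^2}
\le Cs^4\frac{k^2}p+Cm^4s^4\tau^2+o(1).
$$
Since $s^4=\nu^3$, $\tau^2=\nu^2k^2/p$ and $m^4\nu^2\to0$, the right side is at most $C\nu\tau^2+o(1)$. ∎
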